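# Credible, Truthful, and Optimal Auctions in Polynomial Time Are Equivalent to One-Way Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study single-item auctions whose seller may cheat whenever no bidder can detect it. Akbarpour and Li show that the ascending price auction, which takes exponential time in the bit length of the values, is the only optimal strategyproof auction that is *credible* against such a seller. Ferreira and Weinberg escape this trilemma using cryptographic commitments.

We prove that, in their model, there is no escape without cryptography. For every smooth, strongly regular value distribution on $[0,1]$, a polynomial-time, strategyproof, optimal, and computationally credible auction exists *if and only if one-way functions exist*. Necessity holds for any number of rounds, private randomness, and arbitrarily large fines. Sufficiency holds with a constant number of rounds.

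The main step is an unconditional, quantitative trilemma: every strategyproof auction with $R$ expected rounds either loses $1/\mathrm{poly}(R)$ of the optimal revenue or lets the seller gain $1/\mathrm{poly}(R)$ undetectably.

## 1 Introduction

We study a seller who auctions one item and cannot be trusted to follow the announced rules. Akbarpour and Li [AL20] call an auction *credible* if the seller cannot raise expected revenue by cheating in a way that no bidder detects. Their trilemma says that the ascending price auction is the only optimal auction that is both credible and strategyproof. On $k$-bit values it can take about $2^k$ rounds.

Ferreira and Weinberg [FW20] found a way out. Their bidders commit to bids cryptographically and are fined if they fail to reveal them. For MHR distributions, this gives a two-round optimal auction that is strategyproof, and credible against a computationally bounded seller. Later work covers more distributions and more feasibility constraints [EFW22, CFK24, GZ25], again using cryptography.

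Is cryptography actually needed? The trilemma does not say. It concerns deterministic protocols that are exactly optimal and exactly credible against an unbounded seller. Cryptographic auctions also enjoy private randomness, fines, negligible errors, and a seller with limited time. These freedoms might have sufficed on their own, or under a hardness assumption too weak for cryptography.

We show that they do not, and we identify the exact assumption. We use the model of [FW20], in which only the seller knows how many bidders there are. Informally, for any smooth distribution, such as the uniform one:

- A polynomial-time, strategyproof, optimal, computationally credible auction exists if and only if one-way functions exist (Theorem 4.3).
- If a strategyproof auction has $R$ expected rounds and loses at most $cR^{-36}$ of the optimal revenue, the seller can undetectably gain $cR^{-12}$ (Theorem 4.4). So errors of $2^{-k}$ against an unbounded seller require $2^{\Omega(k)}$ rounds.
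- If one-way functions do not exist, this deviation can be run in polynomial time (Theorem 4.5).
- If they do exist, a constant number of rounds suffices (Theorem 4.6).

In particular, proving that any such auction is credible would prove $\mathsf P\neq\mathsf{NP}$. Our deviation never aborts, so fines do not deter it. It never shows inconsistent histories to different bidders, so a public broadcast channel does not prevent it.

### 1.1 Brief Technical Overview

The seller invents some bidders, one of whom has a value slightly above the reserve, and plays them honestly. At one moment, the seller redraws their values and coins, conditioned on everything the real bidders have seen, and continues with the more profitable of the two draws.

Because the reserve is optimal, a fake bid in a window of probability $w$ above it costs only $O(w^2)$. Information about real bids inside the window is worth order $w$. It therefore suffices to show that an inverse-polynomial amount of information leaks while the fake bid can still be changed, and then to take $w$ small.

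Finding this leak is the main step. Split the bidders into two sides. What the transcript says about each side's bid inside the window is described by a measure on $[0,1]$; call these measures $\mu$ and $\nu$. If the seller gains nothing by playing the second side, then $\mu[0,x]-x$ is constant on the support of $\nu$. The same holds with the sides exchanged.

Together, these two conditions make the distribution functions of $\mu$ and $\nu$ inverse to each other, up to translation. A message changes only one of the two measures, so it can hardly change that one either. Yet by the end of the auction the winner's measure has essentially vanished. We prove a robust form of this argument in which errors add up from round to round instead of multiplying. This is what lets it handle polynomially many rounds.

### 1.2 Related Work

Essaidi, Ferreira, and Weinberg [EFW22] achieve a constant expected number of rounds for general distributions. Chitra, Ferreira, and Kulkarni [CFK24] add public broadcast, and Ganesh and Zhang [GZ25] treat matroids. The lower bounds in [FW20, CFK24, GZ25] concern one format, the Deferred Revelation Auction. Chung, Wu, and Shi [CWS25] study cryptographic auctions run by a platform that may collude with its users.

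The closest lower bound after [AL20] is due to Komo, Kominers, and Roughgarden [KKR24]. They show that fake bids are profitable in strategyproof optimal auctions where each bidder moves once. They also show that, for some distributions, one can resist fake bids using an arbitrarily small fraction of the ascending auction's rounds. Nakamura and Okamoto [NO26] show that credibility conflicts with the privacy of losers in deterministic protocols. We know of no earlier result deriving a cryptographic assumption from credibility.

Impagliazzo and Luby [IL89] showed that commitments and other primitives imply one-way functions, and we use their sampling theorem. Similar implications are known for coin flipping [HO14, BHT18]. Hubáček, Nielsen, and Rosen [HNR13] identify the assumptions needed to replace a mediator in a game. The idea of switching a party's input in mid-protocol is standard in lower bounds for secure computation; see for example [MPR10, MOPR11]. Those results do not apply here, because credibility asks for neither privacy nor simulatability. It is one inequality about expected revenue, and the ascending auction satisfies it unconditionally.

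Our positive result combines the auction of [FW20] with the commitments of Lin and Pass [LP15]. The main contribution of this paper is the converse.

### 1.3 Roadmap

Section 2 gives the model and Section 3 a warmup. Section 4 defines the deviation and states our results. Sections 5 through 8 prove them, and Section 9 discusses their scope. Two proofs are deferred to the appendix.

## 2 Preliminaries

### 2.1 Auctions

There is one item and $n$ bidders with quasilinear utilities. Their values are drawn independently from a distribution $D$ on $[0,1]$. Only the seller, also called the auctioneer, knows $n$.

**Communication and rounds.** In each round, every bidder sends a finite bit string to the auctioneer, who then sends one to every bidder. The final messages tell each bidder $i$ whether they win ($\chi_i\in\{0,1\}$) and their net payment $p_i$.

An *auction* consists of a program for the auctioneer and a *truthful* program for the bidders. It terminates with probability one, and each participant has an independent private random tape. All bidders run the same program, so any indices are assigned by the auctioneer. (One may instead give bidders names, and require credibility for every set of $n$ names.)

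Throughout, auctions are individually rational: $0\le p_i\le v_i\chi_i$ when everyone follows their program. In all other executions, arbitrary fines are allowed.

**Definition 2.1 (Strategyproof).** An auction is *strategyproof* if, for every value profile, truthful play maximizes each bidder's expected utility over all strategies when everyone else follows their program. It is *universally strategyproof* if, in addition, fixing all random tapes yields a truthful direct mechanism.

The two notions coincide when the outcome depends only on the values, as it does in [FW20].

**Definition 2.2 (Safe, Credible, Optimal).** A strategy for the auctioneer is a *safe deviation* if, against truthful bidders, both of the following always hold:

- At most one real bidder wins.
- Each real bidder's view could have arisen with the honest auctioneer and some number of other bidders playing some strategies.

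Its *revenue* is the total net payment of the real bidders. An auction is *$\varepsilon$-credible* for $n$ bidders if no safe deviation beats honest play by more than $\varepsilon$ in expected revenue. It is *$\delta$-optimal* for $n$ bidders if honest play earns at least $\mathrm{Rev}_n-\delta$, where $\mathrm{Rev}_n$ is Myerson's optimal revenue.

### 2.2 Computational Assumptions and Basic Cryptography

Let $k$ be the security parameter. An adversary is *efficient* if it is a family of randomized circuits of size $\mathrm{poly}(k)$. A *one-way function* is a polynomial-time function that efficient adversaries invert with only negligible probability.

**Definition 2.3 (Computationally Credible).** A *polynomial-time auction* is a family $(\Pi_k)$ given by programs that run in time $\mathrm{poly}(k,n)$ and read values bit by bit. It is *optimal* for $n$ bidders if $\Pi_k$ is $\mathrm{negl}(k)$-optimal. It is *computationally credible* for $n$ bidders if every efficient safe deviation gains at most $\mathrm{negl}(k)$.

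In [FW20], bounded computation is modeled by forbidding the seller to break one given commitment scheme. To discuss all auctions at once, we quantify over all efficient sellers. We use two known results.

**Theorem 2.4 ([IL89]).** *Suppose one-way functions do not exist. Let $\Phi_k$ be a polynomial-time function on $\mathrm{poly}(k)$ bits, let $z$ be a uniform input, and let $\zeta$ be an inverse polynomial. Then there is an efficient $I$ such that, for infinitely many $k$, the pair $(I(\Phi_k(z)),\Phi_k(z))$ is within statistical distance $\zeta(k)$ of $(z,\Phi_k(z))$.*

An interactive commitment scheme is *statistically binding* if, except with negligible probability, a session with an honest receiver can be opened to at most one value. We call this the *committed value*, and set it to $\bot$ if there is none. An honestly executed session can always be opened to the committer's input.

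Sessions carry tags. Consider an efficient adversary that receives commitments in polynomially many sessions and sends commitments in polynomially many others, with tags and scheduling of its choice. The tags of the second group differ from those of the first. The scheme is *concurrently non-malleable* [LPV08] if the adversary's view, together with its committed values, is computationally indistinguishable for any two choices of the values it receives commitments to.

**Theorem 2.5 ([LP15]; see also [Goy11]).** *If one-way functions exist, there is a constant-round, statistically binding, concurrently non-malleable commitment scheme.*

### 2.3 Virtual Values

Let $D$ have CDF $F$ and density $f$. The *virtual value* of $v$ is $\varphi(v)=v-\frac{1-F(v)}{f(v)}$.

**Definition 2.6 (Smooth).** $D$ is *smooth* if $f$ is positive and Lipschitz on $[0,1]$, and $D$ is $\alpha$-strongly regular for some $\alpha>0$. The latter means that $\varphi(v')-\varphi(v)\ge\alpha(v'-v)$ whenever $v'\ge v$.

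We fix a smooth $D$ throughout. Its *reserve* $r\in(0,1)$ is defined by $\varphi(r)=0$, so $rf(r)=q$, where $q:=1-F(r)$. Constants in $O(\cdot)$ depend only on $D$ and $n$.

In computational statements we also assume that $F$ can be evaluated to $k$ bits in time $\mathrm{poly}(k)$. Truncated values can then be sampled, and $r$ computed, with error $2^{-k}$ in polynomial time.

**Theorem 2.7 ([Mye81]).** *In a strategyproof, individually rational auction, the expected allocations $\bar\chi_i$ and payments $\bar p_i$ satisfy*
$$\bar p_i(\vec v)=v_i\bar\chi_i(\vec v)-\int_0^{v_i}\bar\chi_i(z,\vec v_{-i})\,dz,$$
*and the expected revenue is $\mathbb E[\sum_i\varphi(v_i)\chi_i]$. This is at most $\mathrm{Rev}_n=\mathbb E[\max\{0,\max_i\varphi(v_i)\}]$, which the second-price auction with reserve $r$ attains.*

Write $\chi_i^*,p_i^*$ for the outcome of that second-price auction. Nearly optimal auctions have nearly this outcome, as we prove in Appendix A.

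**Lemma 2.8.** *In a strategyproof, $\delta$-optimal auction, $\Pr[\chi_i\ne\chi_i^*]$ and $\mathbb E|\bar p_i-p_i^*|$ are $O(\sqrt\delta)$. If the auction is universally strategyproof, so is $\mathbb E|p_i-p_i^*|$.*

## 3 A Strawman Auction without Cryptography

One might expect every fast auction to reveal too early whether a value is high or low. The following example shows that the leak can be subtler.

**Example 3.1.** Let $D$ be uniform, so that $r=1/2$ and $\mathrm{Rev}_1=1/4$. Fix an even $m$, and ignore the rounding of values. Bidder 1 announces $u_1=v_1\bmod \frac1m$, and then bidder 2 announces $u_2=v_2\bmod\frac1m$. Each bidder now has $m$ possible values. An ascending auction over these $2m$ candidates finds the winner and the exact second price in $O(m)$ rounds.

Suppose only bidder 1 is real. The residue $u_1$ says nothing about whether $v_1>1/2$. Still, the seller can give a fake bidder 2 a value just below $1/2+u_1$. Bidder 1 then wins with probability $1/2$ and pays about $1/2+u_1$. The seller's expected gain is about $1/(4m)$.

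The seller profits because the real value has become unevenly distributed at a fine scale, while the fake value can still move at that scale. We will show that this happens in every fast auction.

## 4 The Resampling Deviation

Fix an auction and $n\ge1$. Consider its execution with $2n$ bidders, split into two *sides* $\mathcal A$ and $\mathcal B$ of $n$ bidders each. The *state* of a side consists of its values and tapes.

**Steps.** Divide each round into three steps: the messages of one side, the messages of the other side, and the auctioneer's replies. Let $\tau_t$ be the transcript of all messages in the first $t$ steps; it stays constant once the auction ends. A state is *consistent* with a transcript if, given the messages it receives there, it sends the messages recorded there. An execution begins with $\tau$ exactly when the two states and the auctioneer's tape are each consistent with $\tau$.

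**The window.** Fix $0<w\le q/2$. For $x\in[0,1]$ let $y(x):=F^{-1}(F(r)+wx)$, and call $(r,y(1)]$ the *window*. Suppose exactly one value of a side exceeds $r$.

- The side is *high* (event $H$) if that value is above the window.
- The side is *marginal* (event $M$) at *position* $x$ if that value equals $y(x)$.

These events have probabilities
$$q_H=n(q-w)F(r)^{n-1}=\Theta(1),\qquad q_M=nwF(r)^{n-1}=\Theta(w).$$
Given $M$, the position is uniform on $[0,1]$.

Now let there be only $n$ real bidders. The seller may give them the roles of either side, say $\mathcal A$. We use the following notation:

- $\xi$ is the state of the real bidders.
- $\omega$ is the state of $\mathcal B$ together with the auctioneer's tape.
- $P=P(\xi,\omega)\in[0,1]$ is the total payment of $\mathcal A$ in the honest execution on $(\xi,\omega)$.
- $\sigma_t$ is the part of $\tau_t$ that $\mathcal A$ sends or receives.

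Each value of $\sigma_t$ imposes one condition on $\xi$ and one on $\omega$. Hence $\xi$ and $\omega$ are independent given $\sigma_t$.

**Definition 4.1 (Resampling Deviation at Step $t$).**

1. Draw $\omega$ conditioned on $\mathcal B$ being marginal, and run the auction honestly for $t$ steps.
2. Draw an independent $\omega'$ from the conditional distribution of $\omega$ given $\sigma_t$.
3. Let $U(\omega):=\mathbb E[P\mid\sigma_t,\omega]$. Finish the auction with whichever of $\omega,\omega'$ has the larger $U$.

Unless marked otherwise, expectations in this section, Section 6, and Appendix B refer to the honest execution on $(\xi,\omega)$ with $\mathcal B$ marginal. The position of $\mathcal B$ is denoted $x$. Define
$$G_t:=\mathbb E\big|\,\mathbb E[P\mid\sigma_t,\omega]-\mathbb E[P\mid\sigma_t]\,\big|.$$

**Observation 4.2.** *The resampling deviation at step $t$ is safe, pays no fines, and earns at least $\mathbb E[P]+G_t/2$.*

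*Proof.* Both draws are consistent with $\sigma_t$. So the real bidders see exactly the honest execution on $(\xi,\omega)$ or on $(\xi,\omega')$. The revenue is
$$\mathbb E\max\{U(\omega),U(\omega')\}=\mathbb E[P]+\tfrac12\,\mathbb E|U(\omega)-U(\omega')|.$$
By Jensen's inequality over $\omega'$, the last expectation is at least $G_t$. ∎

We now state our results.

**Theorem 4.3 (Main).** *For every smooth $D$ with a polynomial-time computable CDF, the following are equivalent.*

1. *One-way functions exist.*
2. *Some polynomial-time, universally strategyproof auction with a constant number of rounds is optimal and computationally credible for every $n$.*
3. *Some polynomial-time strategyproof auction, with any number of rounds and any fines, is optimal and computationally credible for every $n$.*

It follows from the next three theorems. The first involves no computational assumption.

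**Theorem 4.4.** *For every smooth $D$ and $n\ge1$ there is $c>0$ with the following property. Let $\Pi$ be strategyproof, and universally so if $n>1$. Suppose that, with $2n$ bidders, $\Pi$ lasts $R$ rounds in expectation and is $cR^{-36}$-optimal. Then, with $n$ bidders, some resampling deviation earns at least $\mathrm{Rev}_n+cR^{-12}$.*

Honest play earns at most $\mathrm{Rev}_n$. So a strategyproof auction that is $\varepsilon$-optimal and $\varepsilon$-credible for every $n$ needs $\Omega(\varepsilon^{-1/36})$ expected rounds, already with two bidders.

**Theorem 4.5.** *Suppose one-way functions do not exist. Let $(\Pi_k)$ be a polynomial-time auction that satisfies the hypotheses of Theorem 4.4, with $R=R(k)$, for all large $k$. Then some efficient safe deviation earns at least $\mathrm{Rev}_n+\frac c2R^{-12}$ for infinitely many $k$.*

**Theorem 4.6.** *If one-way functions exist, then statement 2 of Theorem 4.3 holds.*

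*Proof of Theorem 4.3.* Theorem 4.6 gives $1\Rightarrow2$, and $2\Rightarrow3$ is immediate. Now assume 3. Since $R\le\mathrm{poly}(k)$, the negligible revenue loss is eventually below $cR^{-36}$. If one-way functions did not exist, Theorem 4.5 with $n=1$ would give an efficient safe deviation with non-negligible gain. ∎

For universally strategyproof auctions the same argument works with any $n$. Without one-way functions, they fail to be credible at every market size.

## 5 Rigidity of Two Measures

This section does not involve auctions. All measures are finite and atomless on $[0,1]$. Define the *defect*
$$\Delta(\mu,\nu):=\min_{\kappa\in\mathbb R}\int\big|\mu[0,x]-x-\kappa\big|\,d\nu(x).$$
Say that $\mu$ has *discrepancy at most $d$* on an interval $J$ if every subinterval of $J$ has $\mu$-mass within $d$ of its length.

When both defects are small, a discrepancy bound passes from one measure to the other. It is essential that the coefficient of $d$ in the resulting bound is exactly one.

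**Lemma 5.1.** *Let $\eta>0$, and suppose $\Delta(\mu,\nu)\le\eta^2$ and $\Delta(\nu,\mu)\le\eta^2$. Suppose $\nu$ has discrepancy at most $d$ on a closed interval $J$. Obtain $J'$ by removing length $\lambda:=2d+8\eta$ from each end of $J$. Then $\mu$ has discrepancy at most $d+10\eta$ on $J'$.*

*Proof.* Let $g(x):=\mu[0,x]-x-\kappa$ and $h(x):=\nu[0,x]-x-\kappa'$, where $\kappa,\kappa'$ attain the two defects. By Markov's inequality,
$$\nu\{|g|>\eta\}\le\eta,\qquad \mu\{|h|>\eta\}\le\eta. \tag{1}$$
Let $h_-$ and $h_+$ be the minimum and maximum of $h$ on $J$, so that $h_+-h_-\le d$.

First, every subinterval of $J$ of length $\lambda$ has $\mu$-mass at least $2\eta$. Indeed, its two end pieces of length $d+2\eta$ each have $\nu$-mass at least $2\eta$. By (1), each contains a point where $|g|\le\eta$. These two points are at least $4\eta$ apart, so the $\mu$-mass between them is at least $2\eta$.

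Fix $x\in J'$. Since $\mu$ is atomless, there is $x_0\in[x-\lambda,x]$ with $\mu[x_0,x]=2\eta$. By (1), some $a\in[x_0,x]$ has $|h(a)|\le\eta$. In particular $h_-\le\eta$. We claim that
$$g(x)\le5\eta-h_-. \tag{2}$$
This is clear if $g(x)\le3\eta$. Otherwise put $u:=x+g(x)-3\eta>x$. Every $s\in[a,u)\cap[0,1]$ has $\mu[0,s]\ge\mu[0,x]-2\eta$, and so
$$g(s)\ge g(x)-2\eta-(s-x)>\eta.$$
By (1), $\nu[a,u)\le\eta$. On the other hand $\nu[x,x+\lambda)\ge\lambda-d>\eta$. Hence $u<x+\lambda$, and so $u\in J$. Therefore
$$h_-\le h(u)=h(a)+\nu[a,u]-(u-a)\le\eta+\eta-(g(x)-3\eta),$$
which is (2).

Reflecting $[0,1]$ replaces $g(x)$ and $h(x)$ by $-g(1-x)$ and $-h(1-x)$. The same argument thus gives $g(x)\ge-5\eta-h_+$. So $g$ varies by at most $d+10\eta$ on $J'$. ∎

**Corollary 5.2.** *Let $(\mu_t,\nu_t)_{t=0}^T$ be pairs of measures, where $\mu_0$ and $\nu_0$ are Lebesgue measure and at most one of the two changes at each step. Let $\eta:=1/(40T^2)$. If both defects are at most $\eta^2$ for $t=1,\dots,T$, then $\mu_T$ and $\nu_T$ each have total mass at least $1/4$.*

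*Proof.* We show by induction that both measures have discrepancy at most $10\eta t$ on $J_t:=[10\eta t^2,1-10\eta t^2]$. This holds for $t=0$.

At step $t$, one measure is unchanged and has discrepancy at most $10\eta(t-1)$ on $J_{t-1}$. Lemma 5.1 gives the required bound for the other, since
$$\lambda=20\eta t-12\eta\le10\eta\,(t^2-(t-1)^2).$$
Finally, $J_T=[1/4,3/4]$ and $10\eta T\le1/4$. ∎

## 6 Resampling is Profitable

We now prove Theorem 4.4. Write $\Pr_{HH}$ for the honest execution conditioned on both sides being high, and $\Pr_{MH}$ when $\mathcal A$ is marginal and $\mathcal B$ is high.

The probability $q_H$ is bounded below independently of $w\le q/2$. By Markov's inequality we can fix $T=\Theta(R)$, independently of $w$, so that under $\Pr_{HH}$ the auction ends by step $T$ with probability at least $9/10$. Set
$$w:=c_1T^{-6},$$
where the small constant $c_1$ is chosen last. No constant in $O(\cdot)$ below depends on $c_1$. Given $c_1$, take $c$ so small that $cR^{-36}\le w^6$ and $cR^{-12}\le w^2$.

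The errors in Lemma 2.8 are then $O(w^3)$. Conditioned on an event of probability $\Omega(w)$, they are $O(w^2)$.

### 6.1 Some step has a large defect

For a transcript $\tau$, let $A(\tau)$ be the probability that the state of $\mathcal A$ is consistent with $\tau$. Let $A_H(\tau)$ be the same probability given that $\mathcal A$ is high. For $X\subseteq[0,1]$, let
$$A_M(\tau;X):=\Pr[\mathcal A\text{ is consistent with }\tau\text{ and has position in }X\mid\mathcal A\text{ is marginal}].$$
Define $B_H$ and $B_M$ likewise. Let $\pi(\tau)$ be the probability that the auctioneer's tape is consistent with $\tau$. By independence, transcript probabilities factor; for example,
$$\Pr_{HH}[\tau_t=\tau]=\pi(\tau)A_H(\tau)B_H(\tau).$$
Under $\Pr_{HH}$, define the random measures
$$\mu_t:=\frac{A_M(\tau_t;\cdot)}{A_H(\tau_t)},\qquad \nu_t:=\frac{B_M(\tau_t;\cdot)}{B_H(\tau_t)}.$$
They are finite and atomless, and they start as Lebesgue measure. Moreover, $\mu_t$ changes only when $\mathcal A$ speaks, and $\nu_t$ only when $\mathcal B$ speaks.

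**Lemma 6.1.** *After possibly exchanging the names of the sides, some $t\le T$ has $\mathbb E_{HH}[\Delta(\mu_t,\nu_t)]\ge1/(6400\,T^5)$.*

*Proof.* Let $E_{\mathcal A}$ be the event that the auction has ended by step $T$ with a winner in $\mathcal A$. When $\mathcal A$ is marginal and $\mathcal B$ is high, that is the wrong winner. Hence
$$\mathbb E_{HH}\big[\mu_T[0,1]\cdot I(E_{\mathcal A})\big]\le\sum_{\tau\in E_{\mathcal A}}\pi(\tau)A_M(\tau;[0,1])B_H(\tau)=\Pr_{MH}[E_{\mathcal A}]=O(w^2).$$
The same bound holds for $\nu_T$ and the analogous event $E_{\mathcal B}$. Also $\Pr_{HH}[E_{\mathcal A}\cup E_{\mathcal B}]\ge9/10-O(w^2)$, because the optimal auction sells when both sides are high.

For small $c_1$, Markov's inequality now shows that with probability at least $1/2$, one of $\mu_T,\nu_T$ has mass below $1/4$. In that case, by Corollary 5.2, one of the $2T$ defects exceeds $\eta^2$. So one of them has expectation at least $\eta^2/(4T)=1/(6400\,T^5)$. ∎

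From now on the real bidders play this side $\mathcal A$.

### 6.2 Defect is revenue

Let $\vec v$ be the real values. Let $\rho(\vec v,x)$ be the revenue of the second-price auction with reserve $y(x)$ on $\vec v$. This is what $\mathcal A$ pays in the optimal auction when $\mathcal B$ is marginal at position $x$. Its first-order dependence on $x$ is given by
$$\ell(\vec v,x):=rq_M\left(\frac{x\cdot I(\vec v\text{ is high})}{q_H}-\frac{I(\vec v\text{ is marginal at a position}\le x)}{q_M}\right).$$

**Lemma 6.2.** *For every $x$, we have $\mathbb E_{\vec v}[\ell(\vec v,x)]=0$ and $\mathbb E_{\vec v}\,|\rho(\vec v,x)-\rho(\vec v,0)-\ell(\vec v,x)|=O(w^2)$.*

*Proof.* The first claim holds because positions are uniform. For the second, since $f$ is Lipschitz and $rf(r)=q$,
$$y(x)-r=\frac{wx}{f(r)}+O(w^2)=\frac{rq_Mx}{q_H}+O(w^2).$$
Consider the change in revenue when the reserve rises from $r$ to $y(x)$.

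- If $\vec v$ is high, the change is $y(x)-r=\ell+O(w^2)$.
- If $\vec v$ is marginal at a position below $x$, the change is $-r=\ell$.
- If $\vec v$ is marginal at a position above $x$, the change is $O(w)$ and $\ell=0$. This has probability $O(w)$.
- If the highest value is above the window and the second highest is inside it, the change is $O(w)$ and $\ell=0$. This has probability $O(w)$.
- The two highest values are both inside the window with probability $O(w^2)$, and the error is then at most $1$.

In all other cases, both the change and $\ell$ are zero. ∎

Actual payments may differ from $\rho$. We measure the difference by
$$N_t:=\mathbb E\big|\,\mathbb E[P-\rho(\vec v,x)\mid\sigma_t,x]\,\big|.$$

**Lemma 6.3.** *We have $\mathbb E[P]\ge\mathrm{Rev}_n-O(w^2)$. Moreover, for every $t$,*
$$G_t\ge rq_M\,\mathbb E_{HH}[\Delta(\mu_t,\nu_t)]-N_t-O(w^2).$$

*Proof.* By Lemma 2.8, $|\mathbb E[P-\rho(\vec v,x)]|=O(w^2)$. The first claim then follows from Lemma 6.2, since $\mathbb E[\rho(\vec v,0)]=\mathrm{Rev}_n$.

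Given $(\sigma_t,x)$, the state of $\mathcal A$ has its prior distribution conditioned on consistency with $\tau_t$. This condition depends only on $\sigma_t$. Hence $\mathbb E[\rho(\vec v,0)\mid\sigma_t,x]$ does not depend on $x$, and
$$L_t:=\mathbb E[\ell\mid\sigma_t,x]=rq_M\cdot\frac{xA_H(\tau_t)-A_M(\tau_t;[0,x])}{A(\tau_t)}.$$
Put $\kappa:=\mathbb E[P-\rho(\vec v,0)\mid\sigma_t]$, which is a function of $\tau_t$. Since $x$ is a function of $\omega$, Jensen's inequality and Lemma 6.2 give
$$G_t\ge\mathbb E\big|\mathbb E[P\mid\sigma_t,x]-\mathbb E[P\mid\sigma_t]\big|\ge\mathbb E|L_t-\kappa|-N_t-O(w^2).$$
The pair $(\tau_t,x)$ has distribution $\pi(\tau)A(\tau)B_M(\tau;dx)$. Keeping only transcripts with $A_H(\tau)B_H(\tau)>0$,
$$\mathbb E|L_t-\kappa|\ge rq_M\sum_\tau\pi(\tau)A_H(\tau)B_H(\tau)\int\left|x-\mu_t[0,x]-\frac{\kappa(\tau)A(\tau)}{rq_MA_H(\tau)}\right|d\nu_t(x).$$
Each integral is at least $\Delta(\mu_t,\nu_t)$, and the weights are the probabilities under $\Pr_{HH}$. ∎

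Let $G:=\max_{0\le s\le T}G_s$.

**Lemma 6.4.** *For every $t\le T$, $N_t=O(T(G+w^2))$.*

*Proof.* If the auction is universally strategyproof, then $N_t\le\mathbb E|P-\rho|=O(w^2)$ by Lemma 2.8. Otherwise $n=1$ and the price may be a lottery. Appendix B handles this case. ∎

*Proof of Theorem 4.4.* Apply Lemmas 6.3 and 6.4 at the step given by Lemma 6.1. Since $q_M=\Theta(w)$, we get $wT^{-5}=O(T(G+w^2))$. So there is a constant $c_2>0$, independent of $c_1$, with
$$G\ge c_2wT^{-6}-w^2=(c_2/c_1-1)\,w^2.$$
Resample at a step $s$ with $G_s=G$. By Observation 4.2 and Lemma 6.3, this earns at least $\mathrm{Rev}_n+G/2-O(w^2)$. For small enough $c_1$, this is at least $\mathrm{Rev}_n+w^2\ge\mathrm{Rev}_n+cR^{-12}$. ∎

## 7 Resampling is Efficient without One-Way Functions

The deviation needs conditional samples at only one transcript, and that transcript comes from an honest execution. An inverter that works on average is therefore enough.

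*Proof of Theorem 4.5.* Let $b=\mathrm{poly}(k)\ge k$ bound the running time of $\Pi_k$ with $2n$ bidders. Only the first $b$ bits of each value and tape matter, so we truncate all states. The truncated states can be sampled in polynomial time, up to statistical distance $2^{-k}$.

The parameter $w$ from Section 6 is at least an inverse polynomial, and we may take the resampling step $s$ to be at most $3b$. We hard-wire the side, the step $s$, and the first $k$ bits of the window's endpoints.

**A conditional sampler.** Let $\Phi_k$ take a side, a step $t$, and coins for sampling all states from their *unconditioned* prior. Here $t$ ranges over $O(b)$ numbers that include $0,\dots,3b$. It runs the honest auction and outputs the side, $t$, and that side's view $\sigma_t$.

Apply Theorem 2.4 to $\Phi_k$, and map the recovered coins to states. Restricting to our side and step multiplies the error by $O(b)$. So for any inverse polynomial $\zeta$ there is an efficient $S$ with the following property for infinitely many $k$: on average over $\sigma_s$, the output $S(\sigma_s)$ is within distance $\zeta$ of the conditional distribution of $(\xi,\omega)$ given $\sigma_s$.

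Both the average and the conditional distribution here refer to the unconditioned execution. If $\sigma_s$ is instead generated with $\mathcal B$ marginal, the average error is at most $\zeta/q_M$.

**The deviation.** Let $K$ be a parameter.

1. Draw a marginal $\omega$ by rejection sampling with $K$ trials, using an arbitrary $\omega$ if all fail. Run the auction to step $s$.
2. Call $S(\sigma_s)$ independently $K$ times, obtaining pairs $(\xi_j,\omega_j)$.
3. Let $\omega'$ be the first $\omega_j$ that is marginal and consistent with $\sigma_s$. If there is none, let $\omega':=\omega$.
4. Continue with whichever of $\omega,\omega'$ has the larger value of $\frac1K\sum_jP(\xi_j,\cdot)$.

Consistency is checked by replaying the execution. The deviation is therefore always safe, even when $S$ fails.

**Its revenue.** We compare it with Definition 4.1, recalling that revenue lies in $[0,1]$.

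Sampling errors, and mistakes in testing marginality on truncated values, have negligible probability. Rejection sampling fails with probability at most $1/(Kq_M)$. Replacing $S$ by an exact sampler changes the expected revenue by at most $K\zeta/q_M$.

With an exact sampler, $\omega'$ has the required distribution unless no $\omega_j$ is marginal. Let $m(\sigma_s)$ be the probability that $\mathcal B$ is marginal given $\sigma_s$, in the unconditioned execution. Conditioning on marginality reweights $\sigma_s$ by $m/q_M$. So this failure has probability at most
$$\max_{m\in[0,1]}\frac{m(1-m)^K}{q_M}\le\frac1{Kq_M}.$$

Finally, given $\sigma_s$, the $\xi_j$ are independent of each other and of $\omega,\omega'$. Each empirical mean is thus within $1/\sqrt K$ of the corresponding $U$ in expectation. Using the empirical means loses at most $2/\sqrt K$.

The total loss is
$$O\!\left(\frac{K\zeta}{w}+\frac1{Kw}+\frac1{\sqrt K}\right)+\mathrm{negl}(k).$$
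Take $K$ to be a large constant times $w^{-4}$, and then $\zeta$ below a small constant times $w^7$. The loss is then at most $w^2/2$. The ideal deviation earns at least $\mathrm{Rev}_n+w^2$, which proves the theorem. ∎

## 8 A Constant-Round Auction from One-Way Functions

We use the Deferred Revelation Auction of [FW20] with the commitments of Theorem 2.5. The analysis follows their argument for bounded distributions, with a reduction to non-malleability in place of their restriction on the seller.

Bids are multiples of $2^{-k}$ in $[0,1]$. Let $r_k$ be such a multiple within $O(2^{-k})$ of $r$. A truthful bidder's bid $b_i$ is $v_i$ rounded down.

**Definition 8.1.** The auction runs as follows.

- *Setup.* The auctioneer tells each bidder their index and the number of bidders.
- *Commit.* For every ordered pair $i\ne j$, bidder $i$ commits to $b_i$ to bidder $j$ under the tag $(i,j)$. All sessions run in parallel, relayed by the auctioneer.
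- *Reveal.* Each bidder sends their bid and the coins they used as a committer. They *reveal* if these reproduce all their messages as a committer, and otherwise they *conceal*. For each revealing $i$, the auctioneer sends every $j$ the bid $b_i$ and the coins of session $(i,j)$.
- *Resolution.* Let $\theta_i$ be the least multiple of $2^{-k}$ that is at least $r_k$ and beats all other revealed bids, with ties favoring lower indices. A revealing bidder $i$ wins if $b_i\ge\theta_i$, and then pays $\theta_i$. Each concealing bidder pays the winner a fine of $1$.

*Proof of Theorem 4.6.* The auction runs in polynomial time and has a constant number of rounds.

**Strategyproofness and optimality.** A truthful bidder reveals no matter what the others send. So a lone deviator $i$ receives no fines and cannot affect $\theta_i$. They can only lose, or win at price $\theta_i$. Truthful play wins exactly when $v_i\ge\theta_i$, so it is a best response.

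The truthful outcome depends only on the values, so the auction is universally strategyproof. It is $O(2^{-k})$-optimal by Theorem 2.7, because $\varphi$ is Lipschitz.

**Credibility.** Fix an efficient safe deviation and a real bidder $i$. Define $\beta_i$ like $\theta_i$, but from the committed values (other than $\bot$) of the sessions in which $i$ is the receiver.

By safety, every bid forwarded to $i$ comes with coins that reproduce its session. Except with negligible probability, that bid is therefore the committed value. Hence $\theta_i\le\beta_i$, with equality if $i$ sees no concealed bid. This has two consequences.

- If $v_i\ge\beta_i$, then $i$ must win. So at most one real bidder has $v_i\ge\beta_i$.
- The net payment of $i$ is at most $\beta_i\cdot I(v_i\ge\beta_i)$. Indeed, a winner who sees a concealed bid pays at most $1$ and receives at least $1$.

Up to the end of $i$'s commit phase, the seller and the other real bidders form an efficient adversary as in Section 2.2. It receives commitments to $b_i$ under tags $(i,j)$, and sends commitments under the different tags $(j,i)$. The number $\beta_i$ is efficiently computable from its view and its committed values.

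Let $\beta_i^0$ be this number in the experiment where $i$ commits to $0$ instead. It is independent of $v_i$. For fixed $v$, the function
$$\psi_v(\beta):=(\beta-\varphi(v))\cdot I(v\ge\beta)$$
is bounded, and a polynomial-size circuit computes it to within $2^{-k}$. By non-malleability,
$$\big|\mathbb E[\psi_v(\beta_i)\mid v_i=v]-\mathbb E[\psi_v(\beta_i^0)]\big|\le\mathrm{negl}(k).$$
The bound is uniform in $v$, because a worst $v$ can be hard-wired for each $k$.

For every fixed $\beta$, Theorem 2.7 applied to a posted price gives $\mathbb E_{v}[\psi_v(\beta)]=0$. So $\mathbb E[\psi_{v_i}(\beta_i)]$ is negligible. Up to negligible terms, the revenue is therefore at most
$$\mathbb E\Big[\sum_i\beta_i\cdot I(v_i\ge\beta_i)\Big]=\mathbb E\Big[\sum_i\varphi(v_i)\cdot I(v_i\ge\beta_i)\Big]\le\mathrm{Rev}_n.$$
The last step uses that at most one indicator is nonzero. Honest play earns $\mathrm{Rev}_n-O(2^{-k})$, so the gain is negligible. ∎

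## 9 Extensions and Limitations

**Public broadcast.** An auction over a broadcast channel, as in [CFK24], can be viewed as one in which the auctioneer relays every message. Under resampling, all real bidders see one and the same honest execution. Theorems 4.4 and 4.5 therefore hold with broadcast too, provided fake bidders may speak last within a round.

**The polynomial dependence is necessary.** An ascending auction with $m$ price levels takes $O(m)$ rounds for fixed $n$, and is $O(1/m)$-optimal. As observed in [AL20], truthful play remains optimal under any safe deviation from it. So no deviation earns more than $\mathrm{Rev}_n$, and the auction is $O(1/m)$-credible. Against an unbounded seller, the number of rounds needed for error $\varepsilon$ is thus $\varepsilon^{-\Theta(1)}$. We do not determine the exponent.

**Scope.** Some condition on $D$ is needed, since the ascending auction is already fast when $D$ has small finite support. Our lower bound uses fake bidders, as those of [FW20] do, so it does not cover a publicly known set of real bidders. Finally, the auction of Section 8 takes more than two rounds, and we leave open whether one-way functions alone suffice for exactly two.

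## References

[AL20] M. Akbarpour and S. Li. Credible auctions: A trilemma. *Econometrica*, 88(2):425–467, 2020.

[BHT18] I. Berman, I. Haitner, and A. Tentes. Coin flipping of any constant bias implies one-way functions. *Journal of the ACM*, 65(3), 2018.

[CFK24] T. Chitra, M. V. X. Ferreira, and K. Kulkarni. Credible, optimal auctions via public broadcast. In *AFT*, 2024.

[CWS25] H. Chung, K. Wu, and E. Shi. Foundations of platform-assisted auctions. arXiv:2501.03141, 2025.

[EFW22] M. Essaidi, M. V. X. Ferreira, and S. M. Weinberg. Credible, strategyproof, optimal, and bounded expected-round single-item auctions for all distributions. In *ITCS*, 2022.

[FW20] M. V. X. Ferreira and S. M. Weinberg. Credible, truthful, and two-round (optimal) auctions via cryptographic commitments. In *EC*, 2020.

[Goy11] V. Goyal. Constant round non-malleable protocols using one way functions. In *STOC*, 2011.

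[GZ25] A. Ganesh and Q. Zhang. Truthful, credible, and optimal auctions for matroids via blockchains and commitments. arXiv:2507.04592, 2025.

[HNR13] P. Hubáček, J. B. Nielsen, and A. Rosen. Limits on the power of cryptographic cheap talk. In *CRYPTO*, 2013.

[HO14] I. Haitner and E. Omri. Coin flipping with constant bias implies one-way functions. *SIAM Journal on Computing*, 43(2), 2014.

[IL89] R. Impagliazzo and M. Luby. One-way functions are essential for complexity based cryptography. In *FOCS*, 1989.

[KKR24] A. Komo, S. D. Kominers, and T. Roughgarden. Shill-proof auctions. arXiv:2404.00475, 2024.

[LP15] H. Lin and R. Pass. Constant-round nonmalleable commitments from any one-way function. *Journal of the ACM*, 62(1), 2015.

[LPV08] H. Lin, R. Pass, and M. Venkitasubramaniam. Concurrent non-malleable commitments from any one-way function. In *TCC*, 2008.

[MOPR11] H. K. Maji, P. Ouppaphan, M. Prabhakaran, and M. Rosulek. Exploring the limits of common coins using frontier analysis of protocols. In *TCC*, 2011.

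[MPR10] H. K. Maji, M. Prabhakaran, and M. Rosulek. Cryptographic complexity classes and computational intractability assumptions. In *ICS*, 2010.

[Mye81] R. B. Myerson. Optimal auction design. *Mathematics of Operations Research*, 6(1):58–73, 1981.

[NO26] Y. Nakamura and N. Okamoto. Protecting losers undermines auction credibility. arXiv:2610.12204, 2026.

## A Proof of Lemma 2.8

Put $v_0:=r$, and let $j^*$ be the winner, with $j^*=0$ if the item is unsold. All maxima below include the index $0$. By Theorem 2.7 and strong regularity,
$$\delta\ge\mathbb E\big[\varphi(\max_jv_j)-\varphi(v_{j^*})\big]\ge\alpha\,\mathbb E\big[\max_jv_j-v_{j^*}\big].$$
Let $\theta:=\max_{j\ne i}v_j$. If $\chi_i\ne\chi_i^*$, then $\max_jv_j-v_{j^*}\ge|v_i-\theta|$. By Markov's inequality and the boundedness of $f$,
$$\Pr[\chi_i\ne\chi_i^*]\le\Pr\big[|v_i-\theta|\le\sqrt\delta\,\big]+\sqrt\delta/\alpha=O(\sqrt\delta).$$
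Subtracting the payment identities of the two auctions gives
$$|\bar p_i-p_i^*|(\vec v)\le|\bar\chi_i-\chi_i^*|(\vec v)+\int_0^1|\bar\chi_i-\chi_i^*|(z,\vec v_{-i})\,dz.$$
The right side has expectation at most $(1+1/\min f)\Pr[\chi_i\ne\chi_i^*]=O(\sqrt\delta)$. In a universally strategyproof auction, the payment identity holds for each fixing of the tapes. The same bound then applies to $\mathbb E|p_i-p_i^*|$. ∎

## B Proof of Lemma 6.4 for Random Prices

Here $n=1$. The real bidder has value $v$, win indicator $\chi$, and payment $P$. The fake value is $y=y(x)$, so $\rho=y\cdot I(v>y)$. Let $H$ be the event $v>y(1)$.

The idea is that neither party can move the expected price far from $y$. The bidder cannot, by strategyproofness, and the seller cannot unless $G$ is large.

By Lemma 2.8,
$$\Pr[\chi\ne I(v>y)]=O(w^2),\qquad\mathbb E\big|\mathbb E[P-\rho\mid v,x]\big|=O(w^2). \tag{3}$$

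**Only high values matter.** Outside $H$, individual rationality gives
$$(P-\rho)^+\le I\big(\chi\ne I(v>y)\big)+(y(1)-r)\cdot I(r<v\le y(1)).$$
The right side has expectation $O(w^2)$. By (3), $(P-\rho)\cdot I(\neg H)$ also has mean $O(w^2)$ in absolute value. Hence $\mathbb E[\,|P-\rho|\cdot I(\neg H)]=O(w^2)$.

Define the utility shortfall of a high bidder,
$$Z:=\big((v-y)-(v\chi-P)\big)\cdot I(H).$$
On $H$ we have $Z=P-\rho+v(1-\chi)$. Therefore
$$\mathbb E|Z-(P-\rho)|=O(w^2). \tag{4}$$
Let $Z_t:=\mathbb E[Z\mid\sigma_t,x,v]$. By (4), $N_t\le\mathbb E|Z_t|+O(w^2)$. By (3) and (4), $\mathbb E|Z_0|=O(w^2)$. So it suffices to prove, for $1\le t\le T$, that
$$\mathbb E|Z_t-Z_{t-1}|\le2G+O(w^2). \tag{5}$$

**Steps at which the bidder receives nothing.** The distribution of $\omega$ given $(\sigma_t,x)$ does not depend on the bidder's value or strategy. Let $V_t(v)$ be the best expected utility that a bidder with value $v$ can obtain from $\sigma_t$ onward against this distribution.

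Truthful play attains $V_t(v)$ almost surely. Otherwise, switching strategies upon seeing $\sigma_t$ would be profitable at the value profile $(v,y)$. Hence
$$Z_t=(v-y-V_t(v))\cdot I(H).$$
If the bidder speaks at step $t$, then $V_t(v)\le V_{t-1}(v)$, because the message sent was one of the available options. So $Z_t\ge Z_{t-1}$. The two have the same mean, and are therefore equal almost surely. They are also equal if the step adds nothing to the bidder's view.

**High values have nearly equal shortfalls.** Let $\bar Z_t:=\mathbb E[Z\mid\sigma_t,x,I(H)]$. Given $(\sigma_t,x)$ and $H$, draw two independent values $v,v'$. Let $\chi_t(v')$ be the conditional probability that $v'$ wins.

A bidder with value $v$ can continue as $v'$ would, so $V_t(v)\ge V_t(v')+(v-v')\chi_t(v')$. It follows that
$$Z_t(v)-Z_t(v')\le(v-v')(1-\chi_t(v'))\le1-\chi_t(v').$$
The same holds with $v$ and $v'$ exchanged. By Jensen's inequality and (3), for every $t$,
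$$\mathbb E|Z_t-\bar Z_t|\le2\Pr[H\text{ and }\chi=0]=O(w^2). \tag{6}$$

**Steps at which the bidder receives a message.** Such a step does not change the conditional distribution of $v$. So it changes neither $\Pr[H\mid\sigma_t,x]$ nor $\mathbb E[\rho\mid\sigma_t,x]$. Using these two facts in turn, together with (4),
$$\begin{aligned}
\mathbb E|\bar Z_t-\bar Z_{t-1}|&=\mathbb E\big|\mathbb E[Z\mid\sigma_t,x]-\mathbb E[Z\mid\sigma_{t-1},x]\big|\\
&\le\mathbb E\big|\mathbb E[P\mid\sigma_t,x]-\mathbb E[P\mid\sigma_{t-1},x]\big|+O(w^2).
\end{aligned}$$
Both $(\sigma_t,x)$ and $(\sigma_{t-1},x)$ determine $\sigma_{t-1}$ and are determined by $(\sigma_{t-1},\omega)$. By Jensen's inequality, each of the last two conditional expectations is within $G_{t-1}$ of $\mathbb E[P\mid\sigma_{t-1}]$ in expected absolute value.

Thus $\mathbb E|\bar Z_t-\bar Z_{t-1}|\le2G+O(w^2)$. Together with (6), this proves (5). ∎
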